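\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}

\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\nvol}{\widehat{\operatorname{vol}}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Fano manifolds with large Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that the largest total Betti number of an $n$-dimensional Fano manifold is $\exp(n^{2+o(1)})$. The same growth holds for Euler numbers, for lengths of full exceptional collections, and for genera of curves having an $n$-dimensional Fano host.
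\end{abstract}

\section{Introduction}

Fano manifolds of dimension $n$ form a bounded family by Koll\'ar, Miyaoka and Mori \cite{KMM}. Hence the total Betti number $b(X):=\sum_i b_i(X)$ has a maximum $b(n)$ on them, and it is a basic problem to find how fast $b(n)$ grows. The second Betti number is expected to be at most $9n/2$ (see \cite[Introduction]{Cas}), but the other Betti numbers can be far larger. A smooth hypersurface of degree $n+1$ in $\pr^{n+1}$ has $b(X)=n^{(1+o(1))n}$. In the other direction, the degree bound of \cite{KMM} gives an upper bound for $b(n)$ which is doubly exponential in $n$.

For two important classes the hypersurfaces have the right order of magnitude. The degree $(-K_X)^n$ is at most $(n(n+1))^n$ if the Picard number is one \cite{Nad,Cam}, and at most $(n+1)^n$ if $X$ is K\"ahler--Einstein \cite{Fuj}. In both cases $b(X)\leq n^{O(n)}$ follows (see Lemma \ref{betti}). Batyrev \cite{Bat} and Debarre \cite{Deb} found Fano manifolds of much higher degree. Their examples are towers of projective bundles, and so have $b(X)\leq 2^n$.

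We determine the exponent of growth of $\log b(n)$. Let $e(X)$ denote the topological Euler number.

\begin{thm}[Main Theorem]\label{mainthm}
Let $n\geq 5$.
\begin{enumerate}
\item[$(1)$] There is an $n$-dimensional Fano manifold $X$ with
\[
b(X)\geq |e(X)|\geq \tfrac{1}{16}\,3^{n^2/6}.
\]
\item[$(2)$] Every $n$-dimensional Fano manifold $X$ satisfies $b(X)\leq (n+1)^{8n^2}$.
\end{enumerate}
In particular, $\log b(n)=n^{2+o(1)}$.
\end{thm}

The two bounds for $\log b(n)$ differ by a factor of order $\log n$, which we do not remove. Large topology also occurs under strong restrictions on $X$.

\begin{thm}\label{second}
\begin{enumerate}
\item[$(1)$] Fix $\rho\geq 2$. For large $n$ there are $n$-dimensional Fano manifolds $X$ with $\rho_X=\rho$ and $b(X)\geq n^{(\rho-o(1))n}$.
\item[$(2)$] For $n\geq 10$ there is a rational $n$-dimensional Fano manifold having a full exceptional collection of length at least $3^{(n^2-9)/24}$.
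\item[$(3)$] For $n\geq 10$ there are an $n$-dimensional Fano manifold $X$, a smooth projective curve $C$ of genus at least $3^{(n^2-9)/24}$, and a fully faithful exact functor $D^b(C)\to D^b(X)$.
\end{enumerate}
\end{thm}

In the situation of (3), $X$ is called a \emph{Fano host} of $C$. The least dimension of a Fano host was studied by Kiem and Lee \cite{KL}. By the additivity of Hochschild homology, the length in (2) and the genus in (3) are at most $b(X)$. So their largest possible values are also $\exp(n^{2+o(1)})$.

The examples for Theorem \ref{mainthm} are hypersurfaces of Fermat type in towers of the kind used in \cite{Bat,Deb}. For Theorem \ref{second} (2) and (3) we use the Cayley trick, as in \cite{KKLL}. For the upper bound we degenerate the anticanonical cone over $X$ to a K-semistable cone and count its functions. This count is modelled on the volume comparisons of \cite{Fuj,Liu}. Related Izumi type inequalities and boundedness results for such cones are in \cite{Zhu,XZ24}. Effective very ampleness was used in \cite{Zha} to bound weighted volumes from below, and we use it in a similar way.

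\medskip

\noindent\textbf{Notation and terminology.}
The ground field is $\C$. A \emph{Fano manifold} is a smooth projective variety $X$ with $-K_X$ ample, and $\rho_X$ is its Picard number. Projective bundles parametrize rank one quotients.

Let $o\in Y$ be a closed point of an $N$-dimensional klt variety and $v$ be a real valuation centered at $o$. We write $A(v)$ for its log discrepancy, and set
\[
\vol(v):=\lim_{\lambda\to\infty}\frac{\dim\sO_{Y,o}/\{f\mid v(f)>\lambda\}}{\lambda^N/N!},
\qquad
\nvol(v):=A(v)^N\vol(v),
\]
with $\nvol(v)=\infty$ if $A(v)=\infty$. This is the \emph{normalized volume} of \cite{Li}. The log canonical threshold of a regular function $f$ on $Y$ is denoted by $\lct(Y;f)$.

\section{Preliminaries}

We use the following results on normalized volumes.

\begin{thm}\label{stable}
Let $o\in Y=\Spec R$ be an $N$-dimensional klt singularity.
\begin{enumerate}
\item[$(1)$] \textup{(\cite{Blu,Xu,XZ21})} The function $\nvol$ has a minimizer $v$. It is quasi-monomial and unique up to scaling.
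\item[$(2)$] \textup{(\cite{LiuXu})} We have $\nvol(v)\leq N^N$.
\item[$(3)$] \textup{(\cite{LX,XZ25})} The ring $\gr_vR$ is finitely generated and $Y_0:=\Spec\gr_vR$ is klt. The valuation on $Y_0$ defined by the grading has the same log discrepancy and volume as $v$, and it minimizes $\nvol$ at the vertex of $Y_0$.
\end{enumerate}
\end{thm}

By uniqueness, $v$ is invariant under every torus which acts on $Y$ and fixes $o$.

\begin{remark}\label{twist}
Let $Y$ be an affine klt variety with an effective action of a torus $T$. Let $\xi$ be a real linear form on the character lattice, positive on the weight of every nonconstant eigenfunction. We write $\xi(f)$ for its value on the weight of an eigenfunction $f$. For a $T$-invariant quasi-monomial valuation $\nu$ on $Y$, the rule $f\mapsto\nu(f)+\xi(f)$ on eigenfunctions defines a $T$-invariant valuation $\nu_\xi$ centered at the vertex. It is denoted by $\wt_\xi$ if $\nu$ is trivial. We have the standard formula
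\[
A(\nu_\xi)=A(\nu)+A(\wt_\xi).
\]
Indeed, $Y$ is equivariantly birational to a product $B\times T$. An invariant valuation is given by a valuation on $B$ together with a linear form on the character lattice. Some multiple of $K_Y$ is generated by an eigenform, so the log discrepancy is the sum of a function of the first datum and a linear function of the second.
\end{remark}

Next we compare Betti numbers with the degree. By \cite{AS}, the divisor $-\frac{n(n+1)}{2}K_X$ on an $n$-dimensional Fano manifold is base point free. Hence $-qK_X$ is very ample for
\begin{equation}\label{q}
q:=\tfrac12 n(n+1)(n+2)\leq\tfrac12(n+1)^3
\end{equation}
by Castelnuovo--Mumford regularity \cite[\S 1.8]{Laz}.

\begin{lemma}\label{betti}
Let $X$ be a Fano manifold of dimension $n\geq 5$. Then
\[
b(X)\leq(n+1)^{6n}(-K_X)^n.
\]
\end{lemma}

\begin{proof}
Set $B:=-qK_X$. The bundle $\sE:=\Omega_X(2B)$ is globally generated, and $c_1(\sE)=(2n-1/q)B$. By \cite[Corollary 2.6]{DPS},
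\[
0\leq c_i(\sE)\cdot B^{n-i}\leq c_1(\sE)^i\cdot B^{n-i}\leq(2n)^iB^n.
\]
Let $X=X_n\supset\dots\supset X_0$ be successive general hyperplane sections for $B$. The total Chern class of $X_j$ is the restriction of
\[
(1+B)^{-(n-j)}\sum_{i=0}^n(-1)^ic_i(\sE)(1+2B)^{n-i}.
\]
The coefficients of $(1+B)^{-(n-j)}$ in degrees at most $j$ have absolute value at most $2^n$. Thus
\[
|e(X_j)|\leq 2^n\sum_{i=0}^n(2n)^i3^{n-i}B^n\leq(4n+6)^nB^n.
\]
Poincar\'e duality and the Lefschetz hyperplane theorem give
\[
b(X_j)\leq|e(X_j)|+4\sum_{i<j}b_i(X_j)\leq|e(X_j)|+4b(X_{j-1})
\]
for $j\geq 1$, and $b(X_0)=e(X_0)$. Therefore $b(X)\leq 2(16n+24)^nq^n(-K_X)^n$. The assertion follows from \eqref{q}.
\end{proof}

We now introduce the ambient spaces of the examples. Fix integers
\[
m\geq 2,\qquad 3\leq a_j\leq k_j\quad(1\leq j\leq m).
\]
Let $P_1:=\pr^{k_1}$, with hyperplane class $L_1$ and coordinates $z_{1,0},\dots,z_{1,k_1}$. For $j\geq 2$, let
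\[
P_j:=\pr_{P_{j-1}}\bigl(\sO^{\oplus k_j}\oplus\sO(a_{j-1}L_{j-1})\bigr),
\]
with tautological class $L_j$. We omit pullbacks from the notation. The direct summands give fiber coordinates
\[
z_{j,1},\dots,z_{j,k_j}\in H^0(P_j,L_j),\qquad u_j\in H^0(P_j,L_j-a_{j-1}L_{j-1}).
\]
Set $P:=P_m$ and $L:=a_mL_m$.

\begin{lemma}\label{tower}
The divisor $L$ is base point free and big, and $-K_P-L$ is ample. If all $a_j$ and $k_j$ are equal to $3$, then $L^{\dim P}=3^{3m(m+1)/2}$.
\end{lemma}

\begin{proof}
Each $L_j$ is base point free by induction. The equations $z_{j,1}=\dots=z_{j,k_j}=0$ define a section of $P_j\to P_{j-1}$, on which $L_j$ restricts to $a_{j-1}L_{j-1}$. Hence
\[
L_j^{\dim P_j}=(a_{j-1}L_{j-1})^{\dim P_{j-1}}.
\]
This gives bigness and the last assertion. The canonical bundle formula for projective bundles gives
\begin{equation}\label{can}
-K_P-L=\sum_{j=1}^m(k_j+1-a_j)L_j.
\end{equation}
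Every curve in $P$ has positive degree on some $L_j$. So the right hand side is base point free and positive on all curves, and hence ample.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}

We begin with the lower bound. Set $d_j:=a_ja_{j+1}\cdots a_m$.

\begin{proposition}\label{fermat}
There is a Fano manifold $X\in|L|$, of dimension $\sum_jk_j-1$, such that
\[
|e(X)|\geq\frac12\prod_{j=1}^m(d_j-1)^{k_j}.
\]
If $k_m\geq 4$, then $\rho_X=m$.
\end{proposition}

\begin{proof}
Since $d_{j-1}=a_{j-1}d_j$, we can define $F_j\in H^0(P_j,d_jL_j)$ by
\[
F_1:=\sum_{i=0}^{k_1}z_{1,i}^{d_1},\qquad
F_j:=\sum_{i=1}^{k_j}z_{j,i}^{d_j}+u_j^{d_j}F_{j-1}.
\]
Let $X_j\subset P_j$ be the zero scheme of $F_j$, and let $X:=X_m$.

We show by induction that $X_j$ is smooth. This is clear for $j=1$. At a point where some $z_{j,i}$ is nonzero, the fiber of $X_j\to P_{j-1}$ is a smooth hypersurface. At any other point of $X_j$ we have $u_j\neq 0$ and $F_{j-1}=0$, and $dF_j$ is a nonzero multiple of $dF_{j-1}\neq 0$. Thus $X$ is smooth. It is connected since $L$ is nef and big, and it is Fano by adjunction and Lemma \ref{tower}.

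All fibers of $X\to P_{m-1}$ are integral hypersurfaces in $\pr^{k_m}$. If $k_m\geq 4$, then the geometric generic fiber has Picard number one. Hence $\rho_X=\rho_{P_{m-1}}+1=m$ in this case.

A smooth hypersurface of degree $d$ in $\pr^k$ has Euler number
\[
\epsilon(k,d)=k+1+\frac{(1-d)^{k+1}-1}{d}.
\]
Over $P_{j-1}\setminus X_{j-1}$, the fibers of $X_j$ are such hypersurfaces with $(k,d)=(k_j,d_j)$. Over $X_{j-1}$ they are cones, with Euler number
\[
1+\epsilon(k_j-1,d_j)=\epsilon(k_j,d_j)+(1-d_j)^{k_j}.
\]
Therefore
\begin{equation}\label{rec}
e(X_j)=(1-d_j)^{k_j}e(X_{j-1})+\epsilon(k_j,d_j)\prod_{i<j}(k_i+1).
\end{equation}
Set $\mu_j:=(d_j-1)^{k_j}$ and $t_j:=|e(X_j)|/(\mu_1\cdots\mu_j)$. We have $|\epsilon(k_j,d_j)|\leq\mu_j+k_j+1\leq 2\mu_j$ for all $j$. For $i<m$ we have $d_i\geq 9$, and so $(k_i+1)/\mu_i\leq 1/128$. By \eqref{rec},
\[
t_j\geq t_{j-1}-2\cdot 128^{-(j-1)}\quad(j\geq 2).
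\]
Moreover $t_1\geq(d_1-1)/d_1-(k_1+2)/\mu_1\geq 8/9-5/512$. Hence
\[
t_m\geq\frac89-\frac{5}{512}-\frac{2}{127}>\frac12.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm} $(1)$]
Take $m:=\lfloor(n+1)/3\rfloor$ and $k_1:=n+4-3m\geq 3$. Let all other $k_j$ and all $a_j$ be equal to $3$. Then $\dim X=n$. Since $\prod_{i\geq 1}(1-3^{-i})\geq 1/2$, Proposition \ref{fermat} gives
\[
|e(X)|\geq\frac12\prod_{i=1}^m(3^i-1)^3\geq\frac{1}{16}\,3^{3m(m+1)/2}.
\]
Since $3m\geq n-1$, the exponent is at least $(n-1)(n+2)/6\geq n^2/6$.
\end{proof}

We turn to the upper bound. In the rest of this section $X$ is an arbitrary Fano manifold of dimension $n\geq 5$, and
\[
N:=n+1,\qquad R:=\bigoplus_{k\geq 0}H^0(X,-kK_X),\qquad Y:=\Spec R.
\]
The cone $Y$ is klt. Let $v$ be the minimizer of $\nvol$ at its vertex, scaled so that $A(v)=1$, and set $\theta:=\vol(v)$. The smoothness of $X$ gives a lower bound for $\theta$.

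\begin{proposition}\label{step1}
We have $\theta\geq q^{-N}$, where $q$ is as in \eqref{q}.
\end{proposition}

\begin{proof}
The valuation $v$ is $\C^*$-invariant. So there are a valuation $w$ on $X$, possibly trivial, and a number $t>0$ such that $v(s)=w(s)+kt$ for $0\neq s\in R_k$. The valuation defined by the degree has log discrepancy one. Hence $A_X(w)+t=1$ by Remark \ref{twist}.

Take a closed point $x$ in the closure of the center of $w$. Choose $s_0,\dots,s_n\in R_q$ such that $s_0(x)\neq 0$ and $s_1/s_0,\dots,s_n/s_0$ are local coordinates at $x$. A nonzero form $s$ of degree $k$ in $s_0,\dots,s_n$ has multiplicity at most $k$ at $x$. Its log canonical threshold at the smooth point $x$ is then at least $1/k$, and so $w(s)\leq kA_X(w)$. Thus
\[
v(s)\leq kA_X(w)+kqt\leq kq.
\]
By invariance, $v\leq kq$ on every nonzero polynomial of degree at most $k$ in $s_0,\dots,s_n$. These polynomials form a space of dimension $\binom{k+N}{N}$. Letting $k\to\infty$, we obtain $\vol(v)\geq q^{-N}$.
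\end{proof}

The second step converts this into an upper bound for the degree.

\begin{proposition}\label{step2}
We have $(-K_X)^n\leq(nN)^{nN}\theta^{-n}$.
\end{proposition}

\begin{proof}
Let $S:=\gr_vR$ and $Y_0:=\Spec S$. Since $v$ is invariant, $S$ is graded by the group $M\subset\Z\times\R$ generated by the pairs $(\deg s,v(s))$ for nonzero homogeneous $s\in R$. By Theorem \ref{stable}, $M$ is a lattice, and $T:=\Hom(M,\C^*)$ acts on $Y_0$. Let
\[
\eta\colon M\to\Z,\qquad\xi\colon M\to\R
\]
be the projections. Both are positive on the nonzero weights of $S$, and $S_0=\C$. We have
\[
\vol(\wt_\eta)=(-K_X)^n,\qquad\vol(\wt_\xi)=\theta,\qquad A(\wt_\xi)=1,
\]
and $\wt_\xi$ minimizes $\nvol$ at the vertex of $Y_0$.

\begin{claim}\label{izumi}
Every nonconstant eigenfunction $f\in S$ satisfies $\lct(Y_0;f)\geq 1/(N\xi(f))$.
\end{claim}

\begin{proof}[Proof of Claim \ref{izumi}]
By equivariant resolution, the threshold is computed by a $T$-invariant divisorial valuation $\nu$. For $t>0$, the valuation $\nu_t:=(t\nu)_\xi$ has log discrepancy $1+tA(\nu)$ by Remark \ref{twist}.

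Choose eigenfunctions $g_\alpha$ whose classes form a basis of $S/(f)$. Then the $f^kg_\alpha$ form a basis of $S$, and
\[
\nu_t(f^kg_\alpha)\geq\xi(g_\alpha)+k\bigl(\xi(f)+t\nu(f)\bigr).
\]
The function $h(\lambda):=\#\{\alpha\mid\xi(g_\alpha)\leq\lambda\}$ is nondecreasing and is $O(\lambda^n)$. So for each $c>0$,
\[
\#\{(k,\alpha)\mid\xi(g_\alpha)+kc\leq\lambda\}=\frac1c\int_0^\lambda h(s)\,ds+O(\lambda^n).
\]
Comparing $c=\xi(f)$ with $c=\xi(f)+t\nu(f)$, we get
\[
\vol(\nu_t)\leq\frac{\xi(f)}{\xi(f)+t\nu(f)}\,\theta.
\]
Since $\nvol(\nu_t)\geq\theta$, it follows that $(1+tA(\nu))^N\geq 1+t\nu(f)/\xi(f)$. Letting $t\to 0$ gives $\nu(f)\leq N\xi(f)A(\nu)$.
\end{proof}

The weights of $S$ span a strictly convex rational polyhedral cone $\sigma\subset M\otimes\R$.

\begin{claim}\label{edge}
If $u\in M$ is the primitive generator of an extremal ray of $\sigma$, then $\xi(u)\leq(nN)^n/\theta$.
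\end{claim}

\begin{proof}[Proof of Claim \ref{edge}]
Take a nonconstant eigenfunction $g$ whose weight is a multiple of $u$. Since the ray is extremal, the subring $\bigoplus_{k\geq 0}S_{ku}$ is also a quotient of $S$. Hence there is a closed point $p\in Y_0$ with $g(p)=1$ at which all eigenfunctions with weight outside the ray vanish. The subtorus $T':=\ker u$ fixes $p$ and acts on $Z:=\{g=1\}\subset Y_0$.

The action map $T\times Z\to Y_0\setminus\{g=0\}$ is a base change of a nontrivial character $T\to\C^*$, so it is smooth and surjective. Thus $Z$ is klt of dimension $n$. Moreover, a nonconstant eigenfunction $f$ has nonzero germ on $Z$ at $p$, and $\lct(Z;f|_Z)\geq\lct(Y_0;f)$.

Let $\nu$ be the minimizer of $\nvol$ at $p\in Z$, scaled so that $A(\nu)=1$. It is $T'$-invariant, and $\vol(\nu)\leq n^n$ by Theorem \ref{stable}. Set $a:=\xi(u)$ and
\[
V_j:=\bigoplus_{(j-1)a<\xi(\chi)\leq ja}S_\chi\qquad(j\geq 1).
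\]
By Claim \ref{izumi}, every eigenfunction $f\in V_j$ satisfies $\nu(f|_Z)\leq Nja$. Two weights have the same restriction to $T'$ only if they differ by an integer multiple of $u$. So the weights occurring in $V_j$ have distinct restrictions to $T'$. Since $\nu$ is $T'$-invariant, the inequality $\nu(f|_Z)\leq Nja$ holds for every nonzero $f\in V_j$. Hence
\[
\dim V_j\leq(n^n+o(1))\frac{(Nja)^n}{n!}\qquad(j\to\infty).
\]
Summing over $1\leq j\leq k$, we obtain
\[
(\theta+o(1))\frac{(ka)^N}{N!}\leq\Bigl(\frac{(nN)^n}{a}+o(1)\Bigr)\frac{(ka)^N}{N!}\qquad(k\to\infty).
\]
This proves the claim.
\end{proof}

Set $c:=(nN)^n/\theta$. For each $u$ as in Claim \ref{edge}, the number $\eta(u)$ is a positive integer, so $\xi(u)\leq c\,\eta(u)$. Therefore $\xi\leq c\,\eta$ on all of $\sigma$, and
\[
(-K_X)^n=\vol(\wt_\eta)\leq c^N\vol(\wt_\xi)=(nN)^{nN}\theta^{-n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm} $(2)$]
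Propositions \ref{step1} and \ref{step2} give $(-K_X)^n\leq(nNq)^{nN}\leq N^{5nN}$. By Lemma \ref{betti}, we conclude that $b(X)\leq N^{5n^2+11n}\leq N^{8n^2}$.
\end{proof}

\begin{remark}
A lower bound of the same shape holds if we require $K_X$ to be divisible by a fixed integer $r\geq 1$. In Proposition \ref{fermat}, take $k_j=a_j+r-1$ for all $j$, with $a_j=3$ for $j\geq 2$ and $3\leq a_1\leq r+4$. Every sufficiently large dimension $n$ occurs in this way. Then $-K_X=r\sum_jL_j|_X$ by \eqref{can}, and $\log_3b(X)\geq n^2/(2r+4)-O(n)$.
\end{remark}

\section{Proof of Theorem \ref{second}}

For (1), we apply Proposition \ref{fermat} with $m=\rho$ and
\[
a_j=k_j=\lfloor n/\log n\rfloor\quad(j\geq 2),\qquad a_1=k_1=n+1-\sum_{j\geq 2}k_j.
\]
For large $n$ we have $\dim X=n$ and $\rho_X=\rho$. Since $k_1=(1-o(1))n$ and $d_1=n^{\rho-o(1)}$, we get $b(X)\geq\frac12(d_1-1)^{k_1}=n^{(\rho-o(1))n}$.

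For (2) and (3), let $m:=\lfloor(n+2)/6\rfloor\geq 2$, and let all $a_j$ and $k_j$ be equal to $3$. Set $p:=\dim P=3m$. Since $6m\geq n-3$, Lemma \ref{tower} gives
\[
L^p=3^{3m(m+1)/2}\geq 3^{(n^2-9)/24}.
\]
For $r\in\{p-1,p\}$, take general sections $s_1,\dots,s_r\in H^0(P,L)$. Their common zero scheme $Z_r$ is smooth of codimension $r$. Hence
\[
W_r:=\Bigl\{\sum_{i=1}^ry_is_i=0\Bigr\}\subset P\times\pr^{r-1}
\]
is smooth, of dimension $p+r-2\leq n$. It is Fano, because $-K_{W_r}$ is the restriction of $\sO(-K_P-L)\boxtimes\sO(r-1)$. It is rational, because it is a projective bundle over $P\setminus Z_r$. By \cite[Proposition 2.10]{Orl06}, $D^b(W_r)$ has a semiorthogonal decomposition into one copy of $D^b(Z_r)$ and $r-1$ copies of $D^b(P)$.

The scheme $Z_p$ consists of $L^p$ reduced points, and $P$ has a full exceptional collection by \cite{Orl92}. So $W_p$ has a full exceptional collection of length at least $L^p$. Its product with a projective space of suitable dimension proves (2).

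The curve $C:=Z_{p-1}$ is connected by Bertini's theorem, since $L$ is big. Each $L_j-3L_{j-1}$ is effective, and $-K_P=4L_m+\sum_{j<m}L_j$. Hence
\[
-K_P\cdot L^{p-1}\leq\Bigl(4+\sum_{i\geq 1}3^{-i}\Bigr)L_m\cdot L^{p-1}=\frac32L^p.
\]
By adjunction, $2g(C)-2\geq(p-\frac52)L^p$. Since $p\geq 6$, this gives $g(C)\geq L^p$. The product of $W_{p-1}$ with a projective space of suitable dimension proves (3). This finishes the proof of Theorem \ref{second}.

\end{document}
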